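\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand\eps{\varepsilon}
\newcommand\cL{\mathcal{L}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\be{\mathbf{e}}
\newcommand\bp{\mathbf{p}}
\newcommand\dd{\mathsf{d}}
\newcommand\Av{\mathsf{A}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem-a}{Theorem A}

\title{The localization length of the two-dimensional VRJP}
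\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
After a time change, the vertex-reinforced jump process (VRJP) is a random walk among random weights. In two dimensions these weights are known to decay exponentially for every initial weight $a$. We prove that the length on which they decay is asymptotic to a constant multiple of $ae^{2\pi a}$ as $a\to\infty$. This is the two-loop prediction of the renormalization group. We also give matching upper and lower bounds on the fractional moments of the weights, valid at all distances and with absolute constants.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the random environment of the \emph{vertex-reinforced jump process} (VRJP) on the square lattice. We find its rate of decay by comparing the lattice with a coarser copy of itself. We first recall what is known.

\subsection{The VRJP in two dimensions}
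The VRJP \cite{DV} on a graph with edge weights $W$ jumps from $x$ to a neighbour $y$ at rate $W_{xy}$ times one plus the time already spent at $y$. Sabot and Tarr\`es \cite{ST} showed that it is a time change of a walk with random conductances $W_{xy}e^{u_x+u_y}$. The field $u$ is a marginal of Zirnbauer's supersymmetric $H^{2|2}$ sigma model \cite{Z,DSZ}.

Take $W\equiv a$ on $\Z^2$. For small $a$ the conductances decay exponentially \cite{DS,ST,ACK}. For general $a$, Kozma and Peled \cite{KP} and Sabot \cite{S} proved power-law decay, following work of Merkl and Rolles \cite{MR} on the edge-reinforced walk. The bound in \cite{KP} is $\E e^{u_x/2}\le C|x|^{-c/a}$ for $a\ge1$, and it only requires the graph to look like $\Z^2$ in a ball. By \cite{SZ}, power-law decay implies recurrence. Recently Wang and Zeng \cite{WZ} proved that the decay is exponential for every $a$. Their theorems leave open how the rate depends on $a$.

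Physics has a precise prediction for this. According to the renormalization group \cite{Pol,BZ}, the planar $O(n)$ model with $n\ge3$ at a large inverse temperature $\beta$ has correlation length proportional to $\beta^{-1/(n-2)}e^{2\pi\beta/(n-2)}$. The exponential comes from a one-loop calculation and the power from a two-loop calculation. Formally, the $H^{2|2}$ model is the case $n=1$, $\beta=-a$, which gives the length
\[
\xi(a):=a\,e^{2\pi a}.
\]
We prove this prediction. For the $O(4)$ model, results of the same precision have been announced in \cite{O1,O2}; we do not use them.

\subsection{Definitions and statements}
Let $G=(V,E)$ be a finite connected graph with positive weights $W$. Parallel edges are allowed. For $u\in\R^V$ and an edge $e$ oriented from $y$ to $z$, put $\nabla_eu=u_z-u_y$ and $U_e=u_y+u_z$. Define
\begin{equation}\label{eq:rho}
\rho(u):=\frac{\sqrt{D(u)}}{(2\pi)^{(|V|-1)/2}}\exp\Big(-\sum_{y}u_y-\sum_eW_e(\cosh\nabla_eu-1)\Big),
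\end{equation}
where $D(u)=\sum_T\prod_{e\in T}W_ee^{U_e}$ and $T$ runs over spanning trees. For each $o\in V$, the restriction of $\rho$ to $\{u_o=0\}$ is a probability density. It is the law of the environment of the VRJP started at $o$ \cite{ST}, and we write $\P,\E$ for it. On $\Z^2$, with $o$ the origin, $\E e^{su_x}$ denotes the infinite-volume limit (Lemma~\ref{lem:limit}).

The letters $c,C$ denote positive absolute constants which may change from line to line, and the constants in $O(\cdot)$ and $\asymp$ are absolute. Set
\[
\kappa(a,d):=1+\log_+\big(\xi(a)/d\big).
\]
Our first result is the sharp form of the local theorem of \cite{KP}.

\begin{theorem}\label{thm:local}
Let $a\ge1$, $L\ge1$ and $0<s<1$. Suppose that the ball of radius $L$ around $o$ in $G$ is isomorphic to the ball of radius $L$ around the origin in $\Z^2$, and that $W\le a$ on it. Let $x\ne o$ and $d=\min\{d(o,x),L\}$. Then
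\begin{equation}\label{eq:local}
\big(\E e^{su_x}\big)^{\frac1{s(1-s)}}\le C\,\sqrt{\frac{\kappa(a,d)}{a}}\;e^{-cd/\xi(a)}.
\end{equation}
In particular $\P\big(u_x\ge-cd/\xi(a)\big)\le Ce^{-cd/\xi(a)}$.
\end{theorem}

Only the values of $c$ and $C$ can be improved here: the reverse inequality holds, with other constants, for the wired boxes of \S\ref{sec:compare}. In the plane we obtain more.

\begin{theorem}\label{thm:plane}
Consider $\Z^2$ with $W\equiv a\ge1$, and let $0<s<1$.
\begin{enumerate}
\item For every $x\ne o$,
\begin{equation}\label{eq:plane}
c\,\frac{\kappa(a,|x|)}a\,e^{-C|x|/\xi(a)}\le\big(\E e^{su_x}\big)^{\frac1{s(1-s)}}\le C\,\frac{\kappa(a,|x|)}a\,e^{-c|x|/\xi(a)}.
\end{equation}
\item Let $m_s(a):=\liminf_{|x|\to\infty}-|x|^{-1}\log\E e^{su_x}$ be the best exponential rate of decay. There is a constant $\lambda_s\asymp s(1-s)$ such that
\begin{equation}\label{eq:mass}
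m_s(a)=\frac{\lambda_s}{a\,e^{2\pi a}}\big(1+O(a^{-1/20})\big).
\end{equation}
\end{enumerate}
\end{theorem}

The constants do not depend on $s$, so letting $s\to0$ shows that $\exp(\E u_x)$ obeys the bounds \eqref{eq:plane} too. We do not compute $\lambda_s$, and we do not prove that the rate becomes independent of the direction of $x$. The theorem of Wang and Zeng is an input to the proof, used at one fixed value of $a$.

\subsection{Overview of the proof}
Cut the lattice into $b\times b$ blocks, with $b=2$ or $3$. Shrink the resistances $1/W_e$ inside the blocks to zero, and at the same time multiply those between blocks by $b$. The result is again a square lattice with weight $a$, with mesh $b$ times larger. We want to adjust $a$ along the way so that the decay of $\E e^{su_x}$ does not change.

The starting point is a formula (Lemma~\ref{lem:deriv}) for the derivative of $\log\E e^{su_x}$ in $1/W_e$. It is essentially the mean square of the electrical current through $e$, when a unit current flows from $o$ to $x$ in the random network. So the effect of the deformation is a signed sum of squared currents, and the effect of changing $a$ is their plain sum. We show that the first is a fixed multiple of the second, up to a relative error $a^{-10}$ and to terms coming from $o$ and $x$. The error is absorbed by changing $a$ slightly more, or slightly less. Comparing two partial derivatives in this way goes back to Aizenman and Grimmett \cite{AG}. Its advantage here is that $u$ has to be understood only in boxes of size polynomial in $a$, where it is almost constant. Nothing needs to be known about the current on large scales.

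The proportionality of the two sums is a homogenization statement. The obstacle is that $u$ fluctuates equally on all scales, so there is no gap between fine and coarse scales. We create one. By inclusion--exclusion, the quantity of interest is close to a combination of the same quantities for fields from which a band of scales has been deleted (\S\ref{sec:avg}).

This argument gives the new value of $a$ without computing it. To compute it we apply the same comparison to the lowest Fourier mode of $u$ on a torus, whose variance can be expanded directly (\S\ref{sec:loop}). The use of such a finite-volume coupling is borrowed from L\"uscher, Weisz and Wolff \cite{LWW}. Iterating the comparison brings $a$ down to a constant, where \cite{WZ} applies. The limit in \eqref{eq:mass} exists because $\log2/\log3$ is irrational.

\section{Inputs on the environment}\label{sec:inputs}

We have $\rho(u+t)=e^{-t}\rho(u)$ for constant $t$. So for a probability measure $\mu$ on $V$ the function $e^{\langle\mu,u\rangle}\rho(u)$ is defined on $\R^V/\R$, which we identify with $\{u_y=0\}$ for any $y$. Let $Z(\mu)$ be its integral and $\P_\mu$ the normalized measure. Thus $Z(\delta_y)=1$ and $\P=\P_{\delta_o}$. Fix $s\in(0,1)$ and put
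\[
\cL_G(o,x):=-\frac{\log\E e^{su_x}}{s(1-s)}=-\frac{\log Z\big((1-s)\delta_o+s\delta_x\big)}{s(1-s)}\ge0.
\]

Consider the network with conductances $W_ee^{U_e}$. Let $I^{xx'}$ be the unit current from $x$ to $x'$; recall that $|I^{xx'}_e|\le1$. Let $w_{yz}$ be $e^{-u_y-u_z}$ times the effective conductance between $y$ and $z$. For an edge $e$ from $y$ to $z$ put $t_e:=I_e^{yz}=W_e/w_{yz}$.

The first input is a known reduction to two vertices \cite{STZ,SZ,LW}. Write $\psi=e^u$, view $W$ as a symmetric matrix, and let $\beta_x=(W\psi)_x/\psi_x$ and $H=\diag(\beta)-W$. Then $H\psi=0$, and $\psi H\psi$ is the Laplacian of the network. Fix $y\neq z$ and let $V'=V\setminus\{y,z\}$. Let $p,q\ge0$ solve $Hp=Hq=0$ on $V'$, with values $(1,0)$ and $(0,1)$ at $(y,z)$. They depend only on $\beta_{V'}$, and
\[
\psi=\psi_yp+\psi_zq,\qquad w:=w_{yz}=W_{yz}+W_{yV'}H_{V'}^{-1}W_{V'z}.
\]

\begin{lemma}\label{lem:two}
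Let $g_w(v)=\sqrt{w/2\pi}\,e^{-w(\cosh v-1)}$. If $F\ge0$ is homogeneous of degree one then
\[
\int F(\psi)\rho(u)\,du=\int \mathsf m(d\beta_{V'})\int_\R F(e^{-v/2}p+e^{v/2}q)\,g_w(v)\,dv,
\]
where $\mathsf m$ is the law of $\beta_{V'}$ when $y$ and $z$ are identified and serve as the starting vertex. In particular $\mathsf m$ does not depend on $W_{yz}$.
\end{lemma}

\begin{proof}
Normalize $u_z=-u_y=v/2$. The map $u_{V'}\mapsto\beta_{V'}$ is a bijection onto $\{H_{V'}>0\}$ with Jacobian $\det H_{V'}$. The matrix-tree theorem gives $e^{-\sum u}\sqrt D=\sqrt{w\det H_{V'}}$. Also $2\sum_eW_e\cosh\nabla_eu=\sum_V\beta$, and $\beta_y+\beta_z=\langle\eta,H_{V'}^{-1}\eta\rangle+2w(\cosh v-1)$ with $\eta=W_{V'y}+W_{V'z}$. Hence $\rho\,du$ becomes $g_w(v)\,dv$ times
\[
\frac{(2\pi)^{-|V'|/2}}{\sqrt{\det H_{V'}}}\exp\Big(\sum_eW_e-W_{yz}-\tfrac12\sum_{V'}\beta-\tfrac12\langle\eta,H_{V'}^{-1}\eta\rangle\Big)d\beta_{V'}.
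\]
The same change of variables on the graph with $y$ and $z$ identified shows that this is $\mathsf m$.
\end{proof}

The next formula makes explicit a case of Poudevigne's monotonicity theorem \cite{P}; see also \cite{HZ}.

\begin{lemma}\label{lem:deriv}
For every edge $e$ and every $\mu$,
\begin{equation}\label{eq:deriv}
\frac{\partial\log Z(\mu)}{\partial(1/W_e)}=-\frac14\sum_{x,x'}\mu_x\mu_{x'}\,\E_\mu\big[\theta_e\,(I_e^{xx'})^2\big],
\end{equation}
where
\begin{equation}\label{eq:theta}
\theta_e:=\int_0^\infty\lambda\exp\Big(-\lambda\cosh\frac{\nabla_eu}2-\frac{\lambda^2t_e}{8W_e}\Big)d\lambda\in(0,1].
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:two} to the endpoints $y,z$ of $e$ and $F(\psi)=\prod\psi_x^{\mu_x}$. Only $g_w$ depends on $W_e$. Let $\Psi(v)=\int_v^\infty2\sinh(\frac{v'-v}2)g_w(v')\,dv'$, so that $\Psi''-\frac14\Psi=g_w$. With $X=2\cosh\frac v2$ and $Y=2\sinh\frac v2$ we have $2\sinh(\frac{v'-v}2)\,dv'=X\,dX'-Y\,dY'$ and $2(\cosh v-1)=Y^2=X^2-4$. Therefore
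\[
\Psi=Xe^{2w}\bar N(\sqrt wX)-Y\bar N(\sqrt wY),
\]
where $\bar N$ is the standard Gaussian tail. Differentiating in $w$,
\[
-\partial_w\Psi=\frac{2g_w}w\Big(1-\sqrt wX\int_0^\infty e^{-\sqrt wXt-t^2/2}dt\Big)=\frac{2g_w}w\int_0^\infty te^{-\sqrt wXt-t^2/2}dt=\frac{g_w\theta_e}{2w^2}.
\]
Thus $\partial_wg_w=(\frac14-\partial_v^2)(g_w\theta_e/2w^2)$.

Let $f(v)=F(e^{-v/2}p+e^{v/2}q)$ and $h_x=\psi_zq_x/\psi_x$. Then $\partial_v\log\psi_x=h_x-\frac12$ and $\partial_vh_x=h_x(1-h_x)$, which gives
\[
\tfrac14f-f''=\tfrac12f\sum_{x,x'}\mu_x\mu_{x'}(h_x-h_{x'})^2.
\]
The function $h$ is the voltage with $h_y=0$, $h_z=1$. By reciprocity $|I_e^{xx'}|=(W_e/w)|h_x-h_{x'}|$. Two integrations by parts in $v$ now give \eqref{eq:deriv}.
\end{proof}

For $\mu=(1-s)\delta_o+s\delta_x$ the lemma reads
\begin{equation}\label{eq:derivL}
\frac{\partial\cL_G(o,x)}{\partial(1/W_e)}=\tfrac12\E_\mu\big[\theta_e(I^{ox}_e)^2\big]\in[0,\tfrac12].
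\end{equation}
By Lemma~\ref{lem:two}, letting $W_e\to\infty$ contracts $e$. Edges that carry no current have no effect. Hence $\cL$ decreases when weights are increased or vertices are identified, and it increases when we pass to a connected subgraph containing $o$ and $x$. We refer to this as \emph{monotonicity}. Contracting a path from $o$ to $x$ shows that
\begin{equation}\label{eq:path}
\cL_G(o,x)\le\tfrac12\sum_{e\in\text{path}}1/W_e.
\end{equation}

We next show that $u$ is nearly constant on boxes of moderate size. For $\P$ this is in the spirit of \cite{DSZ}. We need it also after biasing by the current, which may be extremely small. From now on $A$ is a large parameter and
\[
\delta:=A^{-2/5}.
\]

\begin{lemma}\label{lem:osc}
Let $\P^*$ be $\P_\mu$, or $\P_\mu$ biased by $\sum_ec_e(I_e^{xx'})^2$ with deterministic $c_e\ge0$.
\begin{enumerate}
\item For $w_0\ge1$ and $t>0$ we have $\P^*(|u_y-u_z|\ge t,\ w_{yz}\ge w_0)\le Ce^{-cw_0t^2}$.
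\item Suppose $G$ contains as a subgraph an $n\times n$ square of $\Z^2$ with weights at least $A/6$, and $\log n\le A^{1/20}$. Then the oscillation of $u$ on the square exceeds $\delta$ with $\P^*$-probability at most $e^{-A^{1/10}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By taking mixtures, it suffices to consider a bias by one $(I^{xx'}_e)^2$, or none. Condition on $\beta_{V'}$ and normalize $\psi=p+e^vq$. The voltage of $I^{xx'}$ which vanishes at $y$ is $\phi/\psi$, where
\[
\phi=H_{V\setminus y}^{-1}\big(\delta_x/\psi_x-\delta_{x'}/\psi_{x'}\big),\qquad H_{V\setminus y}^{-1}=H_{V'}^{-1}+e^vqq^T/w,
\]
the inverses being extended by zero. The current through $e=ij$ is $W_e(\phi_i\psi_j-\phi_j\psi_i)$. So $\psi_x\psi_{x'}I^{xx'}_e$ is a polynomial of degree at most three in $e^v$. By Lemma~\ref{lem:two}, the conditional density of $v$ is proportional to $g_w(v)e^{\lambda(v)}\Pi(e^v)^2$, with $\lambda$ a $C$-Lipschitz function and $\deg\Pi\le3$. Equivalence of norms on cubic polynomials gives, for $w\ge1$,
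\[
\Pi(e^v)^2\le C\big(1+\sqrt w|e^v-1|\big)^6\sqrt w\int_{|v'|\le w^{-1/2}}\Pi(e^{v'})^2dv'.
\]
The conditional density is therefore at most $C\sqrt we^{-wv^2/4}$.

(2) As $w_{yz}\ge W_{yz}$, part (1) lets us assume that $|\nabla u|\le\delta$ in the square. Take a smallest subsquare on which the oscillation exceeds $\delta$. By minimality the oscillation there is at most $5\delta$. By Rayleigh's principle it contains $y,z$ with $|u_y-u_z|>\delta$ and $w_{yz}\ge cA/\log n$. The probability is thus at most $Cn^4\exp(-cA\delta^2/\log n)$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $G_n$ agree with $\Z^2$, with $W\equiv a$, on balls around $o$ of radius tending to infinity. Then $e^{u_x}$ converges in law, and $\E e^{su_x}$ converges, to limits that do not depend on the sequence.
\end{lemma}

\begin{proof}
For a box $\Lambda$ containing $o$ and $x$ let $\psi^\Lambda_x=\sum_yH_{\Lambda\setminus o}^{-1}(x,y)W_{yo}\le\psi_x$. For large $n$ its law does not depend on $G_n$, by the restriction property of $\beta$ \cite[Lemma~5]{SZ}. The ratio $\psi^\Lambda_x/\psi_x$ is the probability that the network walk from $x$ hits $o$ before leaving $\Lambda$. Since $\psi_x\,d\P=d\P_{\delta_x}$, it follows that $\E(\psi_x-\psi_x^\Lambda)$ is the probability that the VRJP from $x$ leaves $\Lambda$ before hitting $o$. By recurrence \cite{KP,S,SZ}, this tends to zero as $\Lambda\uparrow\Z^2$.
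\end{proof}

The last input is the following, in which $\star$ is the vertex obtained by identifying all of $\Z^2\setminus\Lambda$.

\begin{theorem-a}[Wang and Zeng {\cite[Theorem~2]{WZ}}]
Let $W\equiv a>0$ on $\Z^2$ and $0<t<\frac12$. There are $C(a,t),c(a,t)>0$ such that for all finite $\Lambda\subset\Z^2$ and $x,y\in\Lambda$,
\[
\E_{\delta_\star}\big[H_\Lambda^{-1}(x,y)^t\big]\le C(a,t)e^{-c(a,t)|x-y|}.
\]
\end{theorem-a}

Since $\psi_o/\psi_\star=\sum_yH^{-1}_\Lambda(o,y)W_{y\star}$, the case $t=\frac14$ shows that $Z(\frac14\delta_o+\frac34\delta_\star)$ decays exponentially in the radius $n$ of a box $\Lambda$ around $o$. The function $s\mapsto\log Z((1-s)\delta_o+s\delta_\star)$ is convex and vanishes at $0$ and $1$. So, uniformly in $s$,
\begin{equation}\label{eq:WZ}
\cL_{\Lambda\cup\star}(o,\star)\ge c(a)n-C(a).
\end{equation}

\section{Comparing to a coarser lattice}\label{sec:compare}

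We follow three quantities.
\begin{itemize}
\item $\cL(a,x)$ is $\cL_{\Z^2}(o,x)$ with $W\equiv a$.
\item For $n\ge2$ a power of two, $\cL^\star(a,n)$ is $\cL_G(o,\star)$ for the \emph{wired box}. This is the square $\{0,\dots,n-1\}^2$ with $o=(n/2,n/2)$ and with the rest of $\Z^2$ identified to $\star$. The edges to $\star$ have weight $2a$ and the others have weight $a$.
\item On the torus $\T_N=(\Z/N\Z)^2$ let $\mu^\lambda_y=\int_{(y+[0,1]^2)/N}(1+\lambda\cos2\pi z_1)\,dz$ for $0\le\lambda\le1$. With $W\equiv a$, put $\Gamma(a,N):=\log Z(\mu^1)-\log Z(\mu^0)$.
\end{itemize}
The work of the paper lies in the next two propositions. Let $C_0=4\cdot10^6$.

\begin{proposition}\label{prop:step}
For $b\in\{2,3\}$ and large $A$ there are numbers $A^\pm=A\,(1+O(A^{-1/3}))$ with the following properties.
\begin{enumerate}
\item If $|x|\ge A^{C_0}$ then
\[
\cL(A^+,\lfloor x/b\rfloor)-CA^{-4/3}\le\cL(A,x)-\frac{\log b}{2\pi A}\le\cL(A^-,\lfloor x/b\rfloor)+CA^{-4/3}.
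\]
\item If $b=2$ and $n\ge A^{C_0}$ then
\[
\cL^\star(A^+,n/2)-CA^{-4/3}\le\cL^\star(A,n)-\frac{\log2}{4\pi A}\le\cL^\star(A^-,n/2)+CA^{-4/3}.
\]
\item If $b\mid N$ and $A^{1/40}\le\log N\le A^{1/20}$ then $\Gamma(A^\pm,N/b)=\Gamma(A,N)+O(A^{-9})$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:loop}
There is $c_0\in\R$ such that, for large $a$ and $a^{1/40}\le\log N\le a^{1/20}$,
\[
\frac1{16\pi^2\,\Gamma(a,N)}=a-\frac{\log N}{2\pi}+c_0+\frac{\log N}{4\pi^2a}+O\Big(\frac1a\Big).
\]
\end{proposition}

We postpone their proofs to \S\S\ref{sec:currents}--\ref{sec:loop}. Together they identify $A^\pm$. Let $A_0$ be a large absolute constant.

\begin{lemma}\label{lem:flow}
For $0\le j<n$ suppose that $a_j\ge A_0$ and that $a_{j+1}$ is $a_j^+$ or $a_j^-$, with block size $b_j$. Then
\begin{align}
a_j-a_{j+1}&=\frac{\log b_j}{2\pi}+O(1/a_j),\label{eq:onestep}\\
\log\frac{\xi(a_0)}{\xi(a_n)}&=\sum_{j<n}\log b_j+O(a_n^{-1/20}).\label{eq:flow}
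\end{align}
\end{lemma}

\begin{proof}
First let $n\le a_0^{1/20}/10$, so that all $a_j=(1+o(1))a_0$. Put $\lambda=\sum\log b_j$. Take $N'$ with $\log N'=\frac12a_0^{1/20}+O(1)$, and $N=e^\lambda N'$. Proposition~\ref{prop:step}(3) gives $\Gamma(a_n,N')=\Gamma(a_0,N)+O(a_0^{-8})$. By Proposition~\ref{prop:loop},
\[
2\pi(a_0-a_n)=\lambda-\frac1{2\pi}\Big(\frac{\log N}{a_0}-\frac{\log N'}{a_n}\Big)+O(1/a_0).
\]
Hence $2\pi(a_0-a_n)=\lambda+O(a_0^{-19/20})$. Substituting this back,
\[
2\pi(a_0-a_n)=\lambda-\frac\lambda{2\pi a_0}+O(1/a_0),\qquad\log\frac{a_0}{a_n}=\frac\lambda{2\pi a_0}+O(1/a_0).
\]
This proves \eqref{eq:onestep}, and also \eqref{eq:flow} with error $O(1/a_0)$.

Cut a longer sequence into consecutive stretches of this maximal length. A full stretch starting at $a$ lowers it by at least $ca^{1/20}$. So the errors add up to at most $C/a_n+C\int_{a_n}^\infty a^{-21/20}da$.
\end{proof}

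\section{Proof of the main results}

We need two estimates at which to stop the iteration. By \eqref{eq:path}, \eqref{eq:WZ} and monotonicity,
\begin{equation}\label{eq:base1}
c|x|-C\le\cL(a,x)\le C|x|,\qquad cn-C\le\cL^\star(a,n)\le Cn\qquad(1\le a\le A_0).
\end{equation}
Next, let $G$ be a square or a wired box of side $n\le Ca^{C_0}$, with weight $a'\ge a\ge A_0$. Lemma~\ref{lem:osc} and Thomson's principle give $\E_\mu\sum_eI_e^2\le C\log n$. Integrating \eqref{eq:derivL} over $1/a'\in(0,1/a]$ gives $\cL_G\le Ca^{-1}\log n$. By monotonicity,
\begin{equation}\label{eq:base2}
0\le\cL(a,x),\ \cL^\star(a,n)\le C\qquad(a\ge A_0,\quad|x|,n\le a^{C_0}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
(1) Take $b=2$ and fix a sign. Start from $(a_0,x_0)=(a,x)$ and let $a_{j+1}=a_j^\pm$ and $x_{j+1}=\lfloor x_j/2\rfloor$. Stop at the first $n$ with $a_n<A_0$ or $|x_n|<a_n^{C_0}$. By \eqref{eq:onestep},
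\[
\sum_{j<n}\Big(\frac{\log2}{2\pi a_j}+O(a_j^{-4/3})\Big)=\log\frac a{a_n}+O(1).
\]
So by Proposition~\ref{prop:step}(1) the number $\cL(a_n,x_n)+\log(a/a_n)+O(1)$ is a lower bound for $\cL(a,x)$ if the sign is $+$, and an upper bound if it is $-$.

We have $1\le|x_n|\asymp2^{-n}|x|$, so \eqref{eq:flow} gives $|x_n|/\xi(a_n)\asymp|x|/\xi(a)$. If $a_n<A_0$ then $|x_n|\asymp|x|/\xi(a)$ and $\kappa(a,|x|)\asymp1\asymp a_n$, and we apply \eqref{eq:base1}. Otherwise $|x|/\xi(a)\le C$ and $\kappa(a,|x|)\asymp\kappa(a_n,|x_n|)\asymp a_n$, and we apply \eqref{eq:base2}. In both cases
\[
c\frac{|x|}{\xi(a)}-C\le\cL(a,x)-\log\frac a{\kappa(a,|x|)}\le C\frac{|x|}{\xi(a)}+C,
\]
which is \eqref{eq:plane}.

(2) By (1), $h(a):=\log\big(m_s(a)\xi(a)/s(1-s)\big)$ is bounded. The function $m_s$ is non-increasing, and Proposition~\ref{prop:step}(1) gives
\[
m_s(a^+)\le b\,m_s(a)\le m_s(a^-).
\]
Fix a large $a'$ and let $\eps=C_1(a')^{-1/20}$, with $C_1$ a large constant. The gaps in the set $\{i\log2+j\log3:i,j\ge0\}$ tend to zero at infinity. So for all large $a$ this set contains a number $\lambda$ with $\lambda-\log(\xi(a)/\xi(a'))\in[\eps,2\eps]$. Starting from $a$, make the corresponding $i+j$ steps with the sign $+$. By \eqref{eq:flow} the sequence stays above $A_0$ and ends below $a'$. Hence $m_s(a)\ge e^{-\lambda}m_s(a')$, and so $h(a)\ge h(a')-2\eps$.

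The interval $[-2\eps,-\eps]$ and the sign $-$ give $h(a)\le h(a')+2\eps$ in the same way. Thus $h$ has a limit at infinity, and $h(a')$ is within $2\eps$ of it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The argument for (1) above, with Proposition~\ref{prop:step}(2), gives
\begin{equation}\label{eq:wired}
c\frac n{\xi(a)}-C\le\cL^\star(a,n)-\frac12\log\frac a{\kappa(a,n)}\le C\frac n{\xi(a)}+C.
\end{equation}
If $d<16$ then $\kappa(a,d)\asymp a$ and \eqref{eq:local} follows from $\cL\ge0$. Otherwise let $n\in(d/4,d/2]$ be a power of two. Identify all vertices of $G$ outside the square of side $n$ around $o$, and raise the weights to those of the wired box. Monotonicity gives $\cL_G(o,x)\ge\cL^\star(a,n)$, and \eqref{eq:local} follows. The tail bound follows by Markov's inequality. The upper bound in \eqref{eq:wired} is the sharpness claimed after the theorem.
\end{proof}

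\section{Currents in a nearly periodic network}\label{sec:currents}

Fix $b\in\{2,3\}$. The \emph{blocks} are the translates of $\{0,\dots,b-1\}^2$ by $b\Z^2$. Squares and tori are now unions of blocks. Put $\sigma_e=-1$ for edges inside a block and $\sigma_e=b-1$ for edges between blocks, and let
\begin{equation}\label{eq:weights}
r_e=1+\tau\sigma_e,\qquad W_e=a/r_e,\qquad0\le\tau<1,\quad A/2\le a\le2A.
\end{equation}
As $\tau\to1$ the blocks are contracted, and we obtain the square lattice with weight $a$. All estimates below are uniform in $\tau$ and $a$. When $\tau=0$ the blocks play no role.

Orient edges to the right and upwards. A \emph{flow} is a function on the edges. For a square $B$, let $E(B)$ be the set of edges with an endpoint in $B$, and let $\cE_B(I)=\sum_{E(B)}r_eI_e^2$. Given a function $U$ on the edges, call $I$ \emph{$U$-harmonic in $B$} if it has the form $r^{-1}e^U\nabla v$ on $E(B)$ and has no divergence in $B$. Such a flow has no directed cycles. So its value on an edge inside a block is at most the total current entering the block, and therefore
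\begin{equation}\label{eq:acyclic}
\sum_{E(B)}I_e^2\le C\cE_B(I).
\end{equation}

On $\T_n$ use the inner product $\sum r_eI_eI'_e$. The flows split orthogonally into gradients $r^{-1}\nabla v$, constant flows $\zeta\in\R^2$, and curls $\nabla^\perp\phi$ of functions on faces. (Constants are orthogonal to curls because $r$ on a horizontal edge depends only on its column, and similarly for vertical edges.) Let $P$ and $K$ be the projections onto gradients and onto curls, and let $Q=1-P$. Write $\dd$ for the difference operator of a translation by one block, in either direction.

\begin{lemma}\label{lem:reg}
Let $\|U\|_\infty\le c/\log n$ with $c$ small.
\begin{enumerate}
\item If $I$ is $U$-harmonic in the $5\times5$ blocks around a block, then on the edges of that block it is within $C(\max|\dd I|+\osc U\cdot\max|I|)$ of a constant flow. The maxima and the oscillation are over those blocks.
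\item On $\T_n$, $|P(e,e')|+|K(e,e')|\le C(1+d(e,e'))^{-2}$. If $e_0$ is parallel to $e$ and $d(e,e_0)\le c\,d(e,e')$, then $|K(e,e')-K(e_0,e')|\le Cd(e,e_0)\,d(e,e')^{-3}$.
\item If $I$ is $U$-harmonic in a square $B$ of side $n$, then $|I|\le Cn^{-1}\cE_B(I)^{1/2}$ in the middle half of $B$.
\end{enumerate}
Here distances between edges are measured between their midpoints.
\end{lemma}

\begin{proof}
(1) Write down Kirchhoff's node and cycle laws for a block-periodic flow with resistances $r$. Divide the cycle law of each face inside a block by $1-\tau$. This is a finite linear system, with coefficients continuous in $\tau\in[0,1]$. Its solutions are exactly the constant flows. For $\tau<1$ this follows from the decomposition above. For $\tau=1$, the cycle laws force the $b$ edges joining two blocks to carry equal currents, and these determine the flow inside the block. By compactness, an approximate solution is close to a constant flow, uniformly in $\tau$. The periodic extension of $I$ solves the system up to the stated error.

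We next treat $U=0$. If $I=r^{-1}\nabla v$ is harmonic then so is $\dd I=r^{-1}\nabla\dd v$, and $\sum(\dd v)^2\le C\cE_B(I)$. Caccioppoli's inequality, with a cutoff that is constant on blocks, bounds the energy of $\dd I$ in a smaller square by $Cn^{-2}\cE_B(I)$. Iterate this, and use \eqref{eq:acyclic} and the discrete Sobolev inequality. We get $|\dd^jI|\le Cn^{-1-j}\cE_B(I)^{1/2}$ for $j=0,1$ in the middle of $B$. With (1), this gives for parallel edges $e,e_0$ in the middle half
\begin{equation}\label{eq:reg0}
|I_e|\le Cn^{-1}\cE_B(I)^{1/2},\qquad|I_e-I_{e_0}|\le Cd(e,e_0)\,n^{-2}\cE_B(I)^{1/2}.
\end{equation}

(2) The flow $P\delta_{e'}$ is a unit current, so $|P(e,e')|\le1$. Let $d=d(e,e')$ be large, and take disjoint squares $B,B'$ of side $cd$ centred at $e,e'$. If $g$ is supported on $E(B)$ then $Pg$ is $0$-harmonic in $B'$, with energy at most $\|g\|^2$. So $|\langle g,P\delta_{e'}\rangle|=r_{e'}|(Pg)_{e'}|\le C\|g\|/d$. Hence $\cE_B(P\delta_{e'})\le Cd^{-2}$, and \eqref{eq:reg0} gives both bounds for $P$. They pass to $K$, because the kernel of $1-P-K$ is $r_{e'}/n^2$ for parallel edges and zero otherwise. In particular $K$ has norm at most $C\log n$ on $\ell^\infty$ and on unweighted $\ell^2$.

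(3) For a square $B'$ inside $B$, the flow
\begin{equation}\label{eq:h}
h:=I-K\big(1_{E(B')}(1-e^{-U})I\big)
\end{equation}
is $0$-harmonic in $B'$. Let $M=\max_ed_e|I_e|$, where $d_e$ is one plus the distance from $e$ to $B^c$, and let $e$ attain the maximum. If $d_e\le C$ then $M\le C\cE_B(I)^{1/2}$ by \eqref{eq:acyclic}. Otherwise take $B'$ of side about $d_e/2$ centred at $e$. There $|h-I|\le C\|U\|_\infty(\log n)M/d_e$. Applying \eqref{eq:reg0} to $h$ gives $M\le C\cE_B(I)^{1/2}+C\|U\|_\infty(\log n)M$, and the last term can be absorbed.
\end{proof}

Fix the following scales, rounded to suitable multiples of $b$, and a small parameter:
\[
R=A^{10^6},\qquad R_0=A^{-20}R,\qquad R_1=R^3,\qquad\eps=\delta\log R.
\]
For $u$ on $\T_R$ and $\zeta\in\R^2$, the \emph{corrector} $J=J^\zeta(u)$ is the flow such that $J-\zeta$ is a curl and $K(e^{-U}J)=0$. It is locally $U$-harmonic, and it is unchanged when a constant is added to $u$. It is the solution of
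\begin{equation}\label{eq:corrector}
J=\zeta+K\big((1-e^{-U})J\big).
\end{equation}
The Neumann series shows that $J$ is a bounded analytic function, with values in $\ell^\infty$, on the complex ball $\|u\|_\infty\le c/\log R$. If $\|u\|_\infty\le C\delta$ then $\|J-\zeta\|_\infty\le C\eps|\zeta|$, and $J$ is $C|\zeta|\log R$-Lipschitz as a map from $\ell^2$ to $\ell^2$.

The next lemma is a simple case of the large-scale regularity of Avellaneda and Lin \cite{AL}.

\begin{lemma}\label{lem:affine}
Let $B$ be a square of side $R$ and $B_0$ the concentric square of side $R_0$. Let $|u|\le C\delta$ and let $I$ be $U$-harmonic in $B$, with $\cE_B(I)\le R^2$. Regard $u|_B$ as a field on $\T_R$. Then $|I-J^\zeta(u)|\le CA^{-20}$ on $E(B_0)$ for some $|\zeta|\le C$.
\end{lemma}

\begin{proof}
We have $|I|\le C$ on the middle half $B'$. Choose $|\zeta|\le C$ so that $I'=I-J^\zeta$ vanishes on one horizontal and one vertical edge at the centre. Let $|e|$ be one plus the distance from $e$ to the centre. Let $M=\max_{E(B')}|I'_e|/|e|$, attained at $e$. We claim that $M\le C/R$.

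This is clear if $|e|\ge R/100$. Otherwise let $e_0$ be the chosen central edge parallel to $e$, and define $h$ from $I'$ by \eqref{eq:h}. By \eqref{eq:reg0} and Lemma~\ref{lem:reg}(2),
\[
|I'_e|\le|h_e-h_{e_0}|+C\delta M\sum_{e'}|K(e,e')-K(e_0,e')|\,|e'|\le C|e|/R+C\eps M|e|.
\]
The claim follows, and so does the lemma.
\end{proof}

Finally we record a convexity property. Let $\Phi=\frac12\log D$ on $\T_n$. By the matrix-tree theorem, $\Phi=\frac12\log\det(Pe^UP)+\text{const}$, the determinant being taken on the range of $P$. Put $G_P=(Pe^UP)^{-1}$ and $G_Q=(Qe^{-U}Q)^{-1}$, extended by zero. Then $e^U-e^UG_Pe^U=G_Q$, and $t_e$ is the diagonal entry of $e^UG_P$ at $e$. For $f$ on vertices, let $\bar f_e$ be its average over the endpoints of $e$, and let $X=Q\bar fP$. Differentiating in the direction $f$ gives $\partial_f\Phi=\tr(\bar fe^UG_P)$ and
\begin{equation}\label{eq:hess}
\partial_f(e^UG_P)=2G_QXG_P,\qquad\Phi''_u(f,f)=2\tr(X^*G_QXG_P).
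\end{equation}
By Lemma~\ref{lem:reg}(2), with $\|\cdot\|_2$ the unweighted norm,
\begin{equation}\label{eq:HS}
2\tr X^*X=\sum_{e,e'}P(e,e')P(e',e)(\bar f_e-\bar f_{e'})^2\le C\log n\,\|\nabla f\|_2^2.
\end{equation}

Let $\log n\le A^{1/20}$, let $\Omega_n$ be the convex set $\{\osc u\le\delta\}$, and let $\nu_n$ be $\P_{\mu^0}$ conditioned on $\Omega_n$. Write the density of $\P_{\mu^0}$ as $e^{-S}$. By \eqref{eq:hess} and \eqref{eq:HS}, $S''(f,f)\ge cA\|\nabla f\|_2^2$ on $\Omega_n$. The Bakry--\'Emery criterion \cite{BGL} gives
\begin{equation}\label{eq:BE}
\var_{\nu_n}F\le\frac CA\,\E_{\nu_n}\|F'\|^2,\qquad\nu_n\big(F\ge\E_{\nu_n}F+t\big)\le\exp\Big(-\frac{cAt^2}{\sup_{\Omega_n}\|F'\|^2}\Big),
\end{equation}
where $\|F'\|=\sup\{\partial_fF:\|\nabla f\|_2=1\}$. From \eqref{eq:theta}, \eqref{eq:hess} and \eqref{eq:HS} we also get, on $\Omega_n$,
\begin{equation}\label{eq:thetalip}
\theta=1+O(\delta^2),\qquad\|\partial_f\theta\|_2\le C\log n\,\|\nabla f\|_2.
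\end{equation}

\section{Averaging the squared current}\label{sec:avg}

In this section $u\in\Omega_R$ is normalized to have mean zero, and $\E$ refers to $\nu_R$. This measure is invariant under block translations and under quarter turns about the centre of a block. Let $B_0\subset\T_R$ be the central square of side $R_0$. Write $\langle g\rangle$ for $R_0^{-2}$ times the sum of $g$ over the edges starting in $B_0$.

\begin{proposition}\label{prop:avg}
There are a continuous function $\alpha(\tau,a)=O(\eps)$ and a set $\cG\subset\Omega_R$ with $\nu_R(\cG^c)\le Ce^{-A^2R}$ such that, for $u\in\cG$ and $|\zeta|\le1$,
\[
\big|\big\langle(\sigma-\alpha r)\,\theta\,J^\zeta(u)^2\big\rangle\big|\le A^{-10}.
\]
\end{proposition}

Let $\ell_m=A^{400m}$ for $0\le m\le1000$. Put $u^{(0)}=u$, and for $m\ge1$ let $u^{(m)}_y$ be the average of $u$ over the vertices within sup-distance $\ell_m$ of $y$. The \emph{bands} are $d_m=u^{(m-1)}-u^{(m)}$. They satisfy
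\[
\|d_m\|_\infty\le2\delta,\qquad\|d_m\|_2\le C\ell_m\|\nabla u\|_2,\qquad|\nabla u^{(m)}|\le C/\ell_m.
\]
Let $\omega$ be one of the fields $\sigma\theta$, $r\theta$, $1$, and correspondingly let $\bar\omega=0,1,1$. For a field $v$ put
\[
T(\omega,v)=\langle\omega\,J^\zeta(v)^2\rangle,\qquad T_m=T(1,u^{(m)}).
\]
The factor $\theta$ is always evaluated at $u$ itself.

We first treat a field in which the band $d_m$ is missing. The proof is a standard two-scale expansion, with concentration of measure used as in \cite{GO}.

\begin{lemma}\label{lem:twoscale}
Let $1\le m\le1000$, and let $u'$ be the sum of a fixed set of at most $30$ bands $d_j$ with $j<m$. There is a deterministic $\Lambda=\bar\omega+O(\eps)$, continuous in $(\tau,a)$, such that outside an event of probability $Ce^{-A^2R}$,
\[
T(\omega,u'+u^{(m)})=\Lambda T_m+O(A^{-50})\qquad\text{for all }|\zeta|\le1.
\]
\end{lemma}

\begin{proof}
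Put $\eta=A^{-100}$ and $\ell=\lfloor A^{200}\ell_{m-1}\rfloor$. Write $O_2(\eta)$ for a flow $g$ with $\|g\|_2\le C\eta R$. Let $\Av$ average over the translations by $b\{0,\dots,\ell-1\}^2$. Let $U',U''$ be the edge fields of $u'$ and $u^{(m)}$, and let $J^i=J^{\be_i}(u')$ for $i=1,2$.

\emph{The fine field.} Let $g$ be one of $J^i$, $e^{-U'}J^i$, $\omega J^iJ^j$. By \eqref{eq:thetalip} and the Lipschitz bound for correctors, $\|\partial_fg\|_2\le L\|\nabla f\|_2$ with $L=C\ell_{m-1}\log R$. So each $(\Av g)_e$ is $L/\ell$-Lipschitz, and by \eqref{eq:BE} its variance is at most $\eta^2$. The function $R^{-1}\|\Av g-\E g\|_2$ therefore has mean at most $2\eta$, and it is $L/R$-Lipschitz. As $\eta^2R^2/L^2\ge A^2R$, the second part of \eqref{eq:BE} shows that outside an event of the stated probability
\begin{equation}\label{eq:LLN}
\Av g=\E g+O_2(\eta)\qquad\text{for all these }g.
\end{equation}
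The rest of the proof is deterministic.

The flow $J^i-\be_i$ is the curl of a function with bounded increments. Hence $J^i-\Av J^i$ is the curl of a function bounded by $C\ell$, and the periodic flow $\E J^i-\be_i$ is the curl of a bounded function. In the same way, $e^{-U'}J^i$ is a constant plus a bounded gradient. The mean of the constant has components $\E R^{-2}\sum re^{-U'}J^iJ^j$. This matrix is symmetric and invariant under a quarter turn, so it is a scalar $\bar r$. By \eqref{eq:LLN},
\begin{equation}\label{eq:sublinear}
J^i=\be_i+\nabla^\perp\phi^i+O_2(\eta),\qquad e^{-U'}J^i=\bar r\be_i+r^{-1}\nabla v^i+O_2(\eta),
\end{equation}
with $|\phi^i|,|v^i|\le C\ell$. By the same symmetry $\E R^{-2}\sum\omega J^iJ^j=\Lambda\delta_{ij}$, which defines $\Lambda$. It equals $\bar\omega+O(\eps)$ because $\sigma$ has mean zero in each direction.

\emph{The coarse field.} Let $\bar J=J^\zeta(u^{(m)})$. Applying $\dd$ to \eqref{eq:corrector} gives $|\dd\bar J|\le C\log R/\ell_m\le\eta/\ell$. By Lemma~\ref{lem:reg}(1), $\bar J=\sum_i\varphi_i\be_i+O(\eta/\ell)$, where the $\varphi_i$ are bounded, constant on blocks, and have increments $O(\eta/\ell)$. Likewise $e^{-U''}=\varphi_0+O(\eta/\ell)$ for such a function $\varphi_0$.

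\emph{The two together.} Put $\tilde J=\sum_i\varphi_iJ^i$. By \eqref{eq:sublinear} and the product rule,
\begin{align*}
\tilde J&=\bar J+\nabla^\perp\Big(\sum_i\varphi_i\phi^i\Big)+O_2(\eta),\\
e^{-U'-U''}\tilde J&=\bar re^{-U''}\bar J+r^{-1}\nabla\Big(\sum_i\varphi_0\varphi_iv^i\Big)+O_2(\eta).
\end{align*}
In the second line the product rule makes errors only between blocks, where $r\ge1$. Apply $1-K$ to the first line and $K$ to the second, and add. This shows that $\tilde J$ solves \eqref{eq:corrector} for the field $u'+u^{(m)}$ up to $O_2(\eta\log R)$. So $J^\zeta(u'+u^{(m)})=\tilde J+O_2(\eta\log R)$, and
\[
T(\omega,u'+u^{(m)})=\sum_{i,j}\langle\varphi_i\varphi_j\,\omega J^iJ^j\rangle+O\big((R/R_0)\,\eta\log R\big).
\]
Replace $g=\omega J^iJ^j$ by $\Av g$, at a cost $O(\eta+\ell/R_0)$, and then by $\E g$, at a cost $O(\eta R/R_0)$. What remains is $\Lambda T_m+O(\eta)$.
\end{proof}

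\begin{proof}[Proof of Proposition~\ref{prop:avg}]
Let $\cG$ be the event that Lemma~\ref{lem:twoscale} holds for all the boundedly many choices of $\omega$, $m$ and $u'$. Fix $0\le l\le970$. The function $T(\omega,\cdot)$ is bounded and analytic on a ball of radius $c/\log R$. By Cauchy's estimate its $30$th difference satisfies
\[
\sum_{\cS\subset\{l+1,\dots,l+30\}}(-1)^{|\cS|}\,T\Big(\omega,\,u^{(l)}-\sum_{j\in\cS}d_j\Big)=O(\eps^{30}).
\]
If $\cS\ne\emptyset$ and $m=\max\cS$, then the field in this term is $u^{(m)}+\sum_{l<j<m,\,j\notin\cS}d_j$, and Lemma~\ref{lem:twoscale} applies. Therefore, on $\cG$,
\begin{equation}\label{eq:recursion}
T(\omega,u^{(l)})=\sum_{m=l+1}^{l+30}\Lambda_{lm}(\omega)\,T_m+O(\eps^{30}),
\end{equation}
with deterministic coefficients. Here $\Lambda_{l,l+1}=\bar\omega+O(\eps)$. For $m\ge l+2$ we have $\Lambda_{lm}=O(\eps)$, because the signs of the sets with maximum $m$ cancel.

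We claim that for $1\le p\le30$ and $1\le l\le1000-30p$ there is a deterministic $\lambda_{l,p}=1+O(\eps)$ with
\[
T_l=\lambda_{l,p}T_{l+1}+O(\eps^p)\qquad\text{on }\cG.
\]
For $p=1$ this holds because every $T_l$ is $|\zeta|^2+O(\eps)$. Assume it for $p$, and take $\omega=1$ in \eqref{eq:recursion}. Each $T_m$ with $m\ge l+2$ is a bounded deterministic multiple of $T_{l+1}$ up to $O(\eps^p)$, and it appears with a coefficient $O(\eps)$. This gives the claim for $p+1$.

Now use \eqref{eq:recursion} with $l=0$ and the claim with $p=30$. We get $T(\omega,u)=\lambda(\omega)T_1+O(\eps^{30})$, where $\lambda(\omega)=\bar\omega+O(\eps)$ is deterministic and continuous in $(\tau,a)$. Take $\alpha=\lambda(\sigma\theta)/\lambda(r\theta)$, and note that $\eps^{30}=o(A^{-10})$.
\end{proof}

\section{Proof of Proposition~\ref{prop:step}}\label{sec:step}

Let $G$ be a torus, or a wired box with $b=2$, of side at least $A^{C_0}$, with the weights \eqref{eq:weights}. On the edges to $\star$ we halve both $r$ and $\sigma$. Let $\mu$ be any probability measure on $V$ and let $I=I^{xx'}$. On the torus assume $d(x,x')\ge10R_1$, and in the box take $(x,x')=(o,\star)$. Put
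\[
\omega=(\sigma-\alpha r)\theta,\qquad\cE=\sum_{e\in E}r_eI_e^2.
\]
Note that $\cE\ge c$, since the current must leave the block of $x$. For a square $B$, let $B^+$ be $B$ with one more layer of vertices around it.

\subsection*{Step 1: one square}
Let $B$ be a square of side $R$ that avoids $x,x'$, with $B^+$ contained in the torus or in the box. We show that
\begin{equation}\label{eq:square}
\big|\E_\mu\langle\omega I^2\rangle\big|\le CA^{-10}R^{-2}\,\E_\mu\cE_B(I),
\end{equation}
where $\langle\cdot\rangle$ refers to the central square $B_0$ of $B$.

Suppose that $\osc_{B^+}u\le\delta$ and that $u|_B$, as a field on $\T_R$, lies in $\cG$. For $e\in E(B_0)$, consider the unit currents across $e$ in $G$ and in $\T_R$. Both have energy $O(1)$ in $B$, and their difference is $U$-harmonic away from the boundary of $B$. By Lemma~\ref{lem:reg}(3) the two values of $t_e$ differ by $O(1/R)$, and so do the two values of $\theta_e$. Lemma~\ref{lem:affine} and Proposition~\ref{prop:avg} then give $|\langle\omega I^2\rangle|\le CA^{-10}R^{-2}\cE_B(I)$.

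In all cases $|\langle\omega I^2\rangle|\le C\cE_B(I)$. Let $\P^*$ be $\P_\mu$ biased by $\cE_B(I)$. By Lemma~\ref{lem:osc} and Proposition~\ref{prop:avg}, it remains to show that
\begin{equation}\label{eq:transfer}
\P^*\big(\osc_{B^+}u\le\delta,\ u|_B\notin\cG\big)\le e^{CAR}\,\nu_R(\cG^c).
\end{equation}
Normalize $u$ to vanish at a vertex of the ring $B^+\setminus B$. Condition on $u$ outside $B$, with $|u|\le\delta$ on the ring. Fix $y\in B$. On the set $\{u|_B\in\Omega_R,\ |u_y|\le\delta\}$ compare the conditional density of $\P^*$ with the density of $\nu_R$ times the uniform law of $u_y$. It suffices to show that their ratio varies by a factor at most $e^{CAR}$. There are four contributions.
\begin{itemize}
\item The factors $e^{\langle\mu,u\rangle}$ and $e^{\langle\mu^0,u\rangle}$ vary by a bounded factor.
\item The $\cosh$ terms differ only on the $O(R)$ edges that leave $B$ or close it up into a torus. These have weight $O(A)$.
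\item Adding an edge multiplies $D$ by one plus its conductance times the previous effective resistance between its endpoints. Join $B$ to the connected graph $G\setminus B$ by one edge, and then add the other edges leaving $B$. Each of these contributes a factor in $[1,CR]$, and so does each edge that closes up the torus. So both determinants equal that of $B$ alone, times a constant, times $e^{O(R\log R)}$.
\item Let $I,I'$ be the currents for two such fields, with resistances $\mathsf r,\mathsf r'$. Then
\begin{equation}\label{eq:perturb}
\sum\mathsf r'(I-I')^2=\sum(\mathsf r'-\mathsf r)\,I\,(I-I').
\end{equation}
Hence $\cE_B(I-I')\le C\delta^2\cE_B(I)$, and the bias varies by a bounded factor.
\end{itemize}
This proves \eqref{eq:transfer} and \eqref{eq:square}.

\subsection*{Step 2: summing over squares}
We first dispose of the edges near the boundary of the wired box. Extend the voltage, taken to be zero at $\star$, to $\Z^2$ by odd reflections in the lines through the midpoints of the edges to $\star$. Extend $U$ evenly. Since these edges have half resistance, the extended flow is $U$-harmonic away from the images of $o$. Let $e$ be within $2R$ of the boundary. By Lemmas~\ref{lem:reg}(3) and \ref{lem:osc}, $\E_\mu I_e^2$ is at most $CR_1^{-2}$ times the mean energy within distance $2R_1$ of $e$. Summing over such $e$ counts each edge at most $CRR_1$ times. So these edges contribute $O(R/R_1)\E_\mu\cE$ to $\E_\mu\sum I_e^2$.

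Now sum \eqref{eq:square} over all admissible $B$. Each edge starts in $(R_0/b)^2$ of the block translates of $B_0$. Let $\chi^x_e$ be the fraction of these for which $B$ contains $x$, and let $\chi^\star=0$. We get
\begin{equation}\label{eq:sum}
\E_\mu\sum_e\omega_eI_e^2=\E_\mu\sum_e(\chi_e^x+\chi_e^{x'})\,\omega_eI_e^2+O(A^{-10})\,\E_\mu\cE.
\end{equation}

\subsection*{Step 3: the sources}
Let $B^x$ be the square of side $R_1$ centred at the block of $x$. Consider the network on $E(B^x)$ with conductances $We^U$ and with all outer endpoints identified. Let $\hat I$ be its unit current from $x$ to the outside, and let $\hat\theta$ be \eqref{eq:theta} with $t_e$ computed in this network. Define
\[
O_x=\sum_e\chi_e^x(\sigma_e-\alpha r_e)\hat\theta_e\hat I_e^2,\qquad O_\star=0.
\]
Suppose $u$ oscillates by at most $\delta$ on $(B^x)^+$. Then $\hat I$ has energy $O(\log R)$, and $I-\hat I$ is $U$-harmonic in $B^x$. By Lemma~\ref{lem:reg}(3), on the $O(R^2)$ edges where $\chi^x\ne0$ we have $|I-\hat I|\le CR_1^{-1}(\cE+\log R)^{1/2}$, and similarly $|\theta-\hat\theta|\le C/R_1$. Without the assumption, $O_x$ and $\sum\chi^x\omega I^2$ are still $O(R^2)$. By \eqref{eq:sum} and Lemma~\ref{lem:osc},
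\begin{equation}\label{eq:key}
\E_\mu\sum_e\omega_eI_e^2=\E_\mu(O_x+O_{x'})+O(A^{-10})\,\E_\mu\cE.
\end{equation}

Let $\hat I^0$ be $\hat I$ for $u\equiv0$, and let $\gamma_x(\tau)=\sum\chi^x\sigma(\hat I^0)^2=O(\log R)$. Under the same assumption on $u$, \eqref{eq:perturb} shows that $\hat I-\hat I^0$ has energy $O(\delta^2\log R)$. The same bound holds for $\sum(\hat I-\hat I^0)^2$. Indeed, the current inside a block is a linear function of the currents entering it, with coefficients that are smooth in $U$ and independent of $\tau$. Since $\alpha=O(\eps)$ and $\eps\log R\le A^{-1/3}$,
\begin{equation}\label{eq:gamma}
\E_\mu O_x=\gamma_x(\tau)+O(A^{-1/3}).
\end{equation}

To evaluate $\gamma_x$, repeat the derivation of \eqref{eq:key} for the deterministic field $u\equiv0$ and $\omega=\sigma$. Step~1 is then immediate from Lemma~\ref{lem:affine}, as $J^\zeta=\zeta$ and $\langle\sigma\zeta^2\rangle=0$. Take $x'=x+(10R_1,0)$ on a torus, so that $\gamma_{x'}=\gamma_x$. Let $\cR_\tau=O(\log R)$ be the effective resistance between $x$ and $x'$ for the resistances $r$. Then $\partial_\tau\cR_\tau=\sum\sigma I^2=2\gamma_x+O(A^{-9})$. In $\Z^2$ the resistance at distance $n$ is $\frac1\pi\log n+\text{const}+O(n^{-2})$. Letting the torus grow, we obtain
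\begin{equation}\label{eq:intgamma}
\int_0^1\gamma_x(\tau)\,d\tau=-\frac{\log b}{2\pi}+O(A^{-9}).
\end{equation}

\subsection*{Step 4: the interpolation}
By Peano's theorem we may fix, for each sign, a solution of
\[
a'(\tau)=\big(\alpha(\tau,a)\pm A^{-9}\big)a,\qquad a(0)=A.
\]
It satisfies $a=A(1+O(\eps))$ and has a limit $A^\pm$ as $\tau\to1$. Along it
\[
\frac d{d\tau}\frac1{W_e}=\frac1a\big(\sigma_e-\alpha r_e\mp A^{-9}r_e\big).
\]
At $\tau=1$ we have the torus or wired box with side divided by $b$ and weight $A^\pm$. By \eqref{eq:derivL}, \eqref{eq:key} and \eqref{eq:gamma}, with $\gamma_\star=0$,
\[
2a\frac d{d\tau}\cL_G(x,x')=\gamma_x+\gamma_{x'}+O(A^{-1/3})+O(A^{-10})\,\E_\mu\cE\mp A^{-9}\,\E_\mu\sum r\theta I^2.
\]
Lemma~\ref{lem:osc}(1), with the bias $I_e^2$, gives $\E_\mu\theta_eI_e^2\ge\frac12\E_\mu I_e^2$. So the last term dominates the one before it, however large $\E_\mu\cE$ may be. Dropping both gives an upper bound on the derivative for $A^+$, and a lower bound for $A^-$. Integrate in $\tau$ and use \eqref{eq:intgamma}. This proves part (2), where there is one source. It also proves part (1) on tori, and Lemma~\ref{lem:limit} transfers it to $\Z^2$.

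\subsection*{Step 5: the quantity $\Gamma$}
Contracting the blocks maps $\mu^\lambda$ on $\T_N$ to $\mu^\lambda$ on $\T_{N/b}$. Let $\mu$ be $\mu^0$ or $\mu^1$. By Lemma~\ref{lem:osc}, $\Omega_N^c$ has $\P_\mu$-probability at most $e^{-A^{1/10}}$. Hence $\E_\mu\sum_e(I_e^{xx'})^2\le C\log N$ for all $x,x'$. The pairs at distance less than $10R_1$ have total weight $O(R_1^2/N^2)$, and $N$ exceeds every power of $A$. So \eqref{eq:deriv} and \eqref{eq:key} give
\[
\frac d{d\tau}\log Z(\mu)=-\frac1{2a}\E_\mu F_\mu+O(A^{-9}),\qquad F_\mu:=\sum_x\mu_xO_x.
\]

The measures $\mu^0$ and $\mu^1$ give the same mass to each residue class modulo $b$. So $F_{\mu^0}$ and $F_{\mu^1}$ have the same mean under $\nu_N$. The variable $O_x$ depends only on the gradient of $u$ in $(B^x)^+$. It is $R^C$-Lipschitz in this gradient, because the derivative of a unit current with respect to any $U_e$ is bounded by an absolute constant. Thus $\|F_\mu'\|\le R^C/N$, and $\var_{\nu_N}F_\mu\le R^C/N^2$ by \eqref{eq:BE}. Finally, $d\P_\mu/d\nu_N$ is bounded on $\Omega_N$. Hence $\E_{\mu^1}F_{\mu^1}-\E_{\mu^0}F_{\mu^0}=O(A^{-9})$, and part (3) follows.\qed

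\section{Proof of Proposition~\ref{prop:loop}}\label{sec:loop}

Here $\tau=0$ and $A=a$. Expectations refer to $\P_{\mu^0}$ on $\T_N$, which has all the lattice symmetries, and $u$ is normalized to have mean zero. By Lemma~\ref{lem:osc}, under every $\P_\mu$ the event $\Omega_N^c$ has probability smaller than any power of $1/N$, while the moments of $u$ and of the derivatives of $S$ grow at most polynomially in $N$. We may therefore insert or remove the restriction to $\Omega_N$ in the expectations below.

\subsection*{Step 1: the variance of a Fourier mode}
Let $f$ be a non-constant real Fourier mode with $\|\nabla f\|_2=1$. Put $Y=\sum\nabla f\,\nabla u$, $v=\E Y^2$ and $\Xi=\partial_fS$. Integration by parts gives $\E\Xi=0$, $\E\Xi Y=1$ and $\E\Xi^2=\E S''(f,f)$. So $\Delta:=\Xi-Y/v$ is orthogonal to $1$ and $Y$, and
\[
\E S''(f,f)-1/v=\E\Delta^2=\min_\lambda\var(\Xi-\lambda Y).
\]
By translation invariance there is $\lambda_f$ with $\Phi_0''(f,g)=\lambda_f\sum\nabla f\,\nabla g$ for all $g$. For $\lambda=a-\lambda_f$,
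\[
\partial_g(\Xi-\lambda Y)=a\sum(\cosh\nabla u-1)\nabla f\,\nabla g-(\Phi''_u-\Phi''_0)(f,g).
\]
On $\Omega_N$ the last term is $O(\delta\log N)\|\nabla g\|_2$, by \eqref{eq:hess} and \eqref{eq:HS}. Also $a^2\E(\cosh\nabla_eu-1)^2\le C$ by Lemma~\ref{lem:osc}(1). So \eqref{eq:BE} gives $\E\Delta^2\le C/a$.

Next, $\partial_a\log Z(\mu^0)=(N^2-1)/2a-2N^2\E(\cosh\nabla_eu-1)$, and by \eqref{eq:deriv} this is $O(a^{-2}\log N)$. Hence $a\E\cosh\nabla_eu=a+\frac14+O(1/N)$, and
\begin{equation}\label{eq:variance}
1/v=a+\tfrac14-\E\Phi''_u(f,f)+O(1/a).
\end{equation}
In particular $1/v=a+O(\log N)$ for every mode. With $d(q)=(e^{iq_1}-1,e^{iq_2}-1)$ this says that, for $q\ne0$,
\begin{equation}\label{eq:cov}
\hat C(q):=N^{-2}\,\E\Big|\sum_yu_ye^{-iq\cdot y}\Big|^2=\frac{1+O(a^{-1}\log N)}{a|d(q)|^2}.
\end{equation}

\subsection*{Step 2: from the variance to $\Gamma$}
From now on $f$ is proportional to $\mu^1-\mu^0$. Its momentum is $\bp=(p,0)$, where $p=2\pi/N$. We have $\langle\mu^1-\mu^0,u\rangle=\lambda_1Y$ with $\lambda_1^2=1/8\pi^2+O(N^{-2})$. So $\Gamma=\log M(\lambda_1)$, where $M(\lambda)=\E e^{\lambda Y}$. Integration by parts gives $\E\Xi e^{\lambda Y}=\lambda M$, that is,
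\[
M'=\lambda vM-v\,\E\Delta e^{\lambda Y}.
\]
Translation invariance gives $\E Y=\E Y^3=0$, so $\Delta$ is orthogonal to $Y^2$ as well. By \eqref{eq:BE}, $\E Y^6\le Ca^{-3}$, and $Y$ is bounded on $\Omega_N$. Taylor's formula and the Cauchy--Schwarz inequality give $\E\Delta e^{\lambda Y}=O(a^{-2})$ for $0\le\lambda\le\lambda_1$. (Off $\Omega_N$, use that $e^{\lambda Y}$ is proportional to the density of $\P_{\mu^{\lambda/\lambda_1}}$.) Thus $\Gamma=v/16\pi^2+O(a^{-3})$. In view of \eqref{eq:variance}, it remains to prove that
\begin{equation}\label{eq:goal}
\E\Phi''_u(f,f)=\frac{\log N}{2\pi}+\text{const}-\frac{\log N}{4\pi^2a}+O(1/a).
\end{equation}

\subsection*{Step 3: expansion of the Hessian}
Expand \eqref{eq:hess} in $U$, using
\begin{align*}
G_P&=P-PUP+\tfrac12PU\Sigma UP+O(\delta^3),\\
G_Q&=Q+QUQ-\tfrac12QU\Sigma UQ+O(\delta^3),
\end{align*}
where $\Sigma=P-Q$ and the errors are in operator norm. The linear terms have mean zero. By \eqref{eq:HS} the remainder is $O(\delta^3\log N)=O(1/a)$. So
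\[
\E\Phi''_u(f,f)=2\tr X^*X+\E\tr\big[(X^*X-XX^*)U\Sigma U-2X^*UXU\big]+O(1/a).
\]
By translation invariance we may evaluate the right side at $f=e^{i\bp\cdot y}$ and divide by $\|\nabla f\|_2^2=4\pi^2+O(N^{-2})$.

Pass to momenta $k\in p\Z^2$ modulo $2\pi$. The symbol $P(k)$ is the projection of $\mathbb C^2$ onto $d(k)$, and $P(0)=0$. The operator $X$ takes momentum $k$ to $k+\bp$, with the matrix
\[
X_k=Q(k+\bp)\diag\big(\tfrac{1+e^{ip}}2,1\big)P(k),\qquad|X_k|\le Cp/|k|,\qquad X_0=0.
\]
The mode $q$ of $u$ enters $U$ through the matrix $M_q=\diag(1+e^{iq_1},1+e^{iq_2})$. Put
\begin{multline*}
\vartheta(k,q)=\tr\big[X_k^*X_k\,M_q^*\Sigma(k+q)M_q\big]-\tr\big[X_kX_k^*\,M_q^*\Sigma(k+\bp+q)M_q\big]\\
-2\operatorname{Re}\tr\big[X_k^*M_q^*X_{k+q}M_q\big].
\end{multline*}
Let $\Theta(q)$ be the average of $\sum_k\vartheta(k,\cdot)$ over the four rotations of $q$ by quarter turns. Since $\hat C$ is invariant under these rotations,
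\begin{equation}\label{eq:fourier}
4\pi^2\,\E\Phi''_u(f,f)=2\sum_k|X_k|^2+\frac1{N^2}\sum_{q\ne0}\hat C(q)\Theta(q)+O(1/a),
\end{equation}
where $|X_k|$ is the Hilbert--Schmidt norm. Below we use that $P(k)-kk^T/|k|^2$ is $O(|k|)$ and has a bounded gradient.

\subsection*{Step 4: one loop}
For $k=pj$ with $0<|j|_\infty\le\sqrt N$, the number $|X_k|^2$ is within $O(p/|j|)$ of the squared sine of the angle between $j$ and $j+\be_1$ (read as $1$ if $j=-\be_1$). This squared sine does not depend on $N$, and it equals $j_2^2|j|^{-4}+O(|j|^{-3})$. For the other $k$ we have $|X_k|^2=p^2h(k)+O(p^3|k|^{-3})$, where $h$ does not depend on $N$, $h(k)=k_2^2|k|^{-4}+O(|k|^{-1})$ and $|\nabla h|\le C|k|^{-3}$. Comparing with integrals, each of the two ranges contributes $\frac\pi2\log N+\text{const}+O(N^{-1/2})$. Hence
\begin{equation}\label{eq:oneloop}
2\sum_k|X_k|^2=2\pi\log N+\text{const}+O(N^{-1/2}).
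\end{equation}

\subsection*{Step 5: two loops}
Let $\eps_q=|q|+p/|q|$. We claim that
\begin{equation}\label{eq:twoloop}
\Theta(q)=-2\pi+O(\eps_q^{\,c}).
\end{equation}
Let $T\ge4$, and split the sum over $k$ into four regions.

(i) $0<|k|\le|q|/T$. Here $\vartheta=\tr[(X_k^*X_k-X_kX_k^*)M_q^*\Sigma(q)M_q]+O\big(p^2/(|k||q|)\big)$. Now
\[
M_q^*\Sigma(q)M_q=\frac8{|d(q)|^2}\big(\sin q_i\sin q_j\big)_{i,j}-\diag\big(|1+e^{iq_1}|^2,|1+e^{iq_2}|^2\big).
\]
The average of this matrix over the rotations of $q$ is a scalar, so the main term averages to zero. The errors sum to $O(1/T)$.

(ii) $|k+q|\le|q|/T$. The bound $|X_k|\le Cp/|k|$ alone shows that this region contributes $O(1/T+p^2/|q|^2)$.

(iii) $|k|\ge T|q|$. Replace $M_q$ by $2$, and $q$ by $0$ in the arguments of $\Sigma$ and $X$. This changes $\vartheta$ by $O(p^2|q|/|k|^3)$ and turns it into $4(1+1-2)|X_k|^2=0$. The errors sum to $O(1/T)$.

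(iv) All other $k$. For $T=4$ this region contributes $O(1)$. So $\Theta$ is bounded, and we may assume that $\eps_q$ is small. Replace $M_q$ by $2$, $P(k)$ by $\mathbf t\mathbf t^T$ and $X_k$ by $-p\,(\partial_1\arg k)\,\mathbf n\mathbf t^T$, where $\mathbf t=k/|k|$ and $\mathbf n=\mathbf t^\perp$. Drop $\bp$ in the argument of $\Sigma$, and replace the sum by an integral. The total error is $O(T^C\eps_q)$. If $\phi$ is the angle between $k$ and $k+q$, the summand has become
\[
8p^2\big[(\partial_1\arg k)^2\cos2\phi-(\partial_1\arg k)\big(\partial_1\arg(k+q)\big)\cos^2\phi\big].
\]
Rotating $q$ by a quarter turn amounts to replacing $\partial_1$ by $\partial_2$. So the contribution to $\Theta(q)$ is the integral over region (iv) of
\begin{equation}\label{eq:integrand}
4\Big[\frac{\cos2\phi}{|k|^2}-\frac{\cos^3\phi}{|k||k+q|}\Big]dk.
\end{equation}

Identify $\R^2$ with $\mathbb C$ and use the bipolar coordinates $e^{t+i\phi}=(k+q)/k$. Then \eqref{eq:integrand} becomes
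\[
2\,\frac{e^t\cos2\phi-\cos^3\phi}{\cosh t-\cos\phi}\,d\phi\,dt.
\]
We may extend the integral to all $(t,\phi)$, integrating first in $\phi$, at a cost $O(1/T)$. Indeed, \eqref{eq:integrand} is $O(|q||k|^{-3})$ at infinity and $O(1/|q||k+q|)$ near $-q$, while the circle $|k|=|q|/T$ is the curve $t=\log T+O(1/T)$, beyond which the $\phi$-integral is $O(e^{-t})$. Now use
\[
\int_0^{2\pi}\frac{\cos n\phi\;d\phi}{\cosh t-\cos\phi}=\frac{2\pi e^{-n|t|}}{\sinh|t|},\qquad\cos^3\phi=\tfrac34\cos\phi+\tfrac14\cos3\phi,
\]
and add the contributions of $t$ and $-t$. The integral equals
\[
4\pi\int_0^\infty\frac{e^{-t}+e^{-3t}-\frac32e^{-t}-\frac12e^{-3t}}{\sinh t}\,dt=-4\pi\int_0^\infty e^{-2t}dt=-2\pi.
\]
Taking $T$ to be a small negative power of $\eps_q$ proves \eqref{eq:twoloop}.

Finally, $N^{-2}\sum_{q\ne0}|d(q)|^{-2}=\frac1{2\pi}\log N+O(1)$ and $N^{-2}\sum_{q\ne0}\eps_q^{\,c}|d(q)|^{-2}=O(1)$. By \eqref{eq:cov} and \eqref{eq:twoloop}, the second sum in \eqref{eq:fourier} is $-a^{-1}\log N+O(1/a)$. Together with \eqref{eq:oneloop} this gives \eqref{eq:goal}.\qed

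\end{document}
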